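\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\sgn}{sgn}
\def\one{\mathbf 1}\def\ot{\otimes}\def\St{\mathrm{St}}\def\alt{\mathbf a}
\def\V{\mathcal V}\def\CF{\mathcal F}\def\CO{\mathcal O}\def\CS{\mathcal S}
\def\CI{\mathcal I}\def\CJ{\mathcal J}\def\CQ{\mathcal Q}\def\CM{\mathcal M}
\def\BL{\mathbb L}\def\BM{\mathbb M}\def\BB{\mathbb B}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\Fp{\mathbb F_p}
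\def\uEnd{\underline{\End}\,}

\begin{document}

\title[Specht's problem up to nilpotence]{Specht's problem up to nilpotence for associative algebras over commutative Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Specht's problem has a positive solution for affine algebras over any commutative Noetherian ring $C$, and a negative one in infinitely many variables in positive characteristic. We prove that this failure is entirely nilpotent. The free associative $C$-algebra of countable rank satisfies the ascending chain condition on T-semiprime T-ideals. Thus every system of identities is equivalent, up to nilpotence, to a finite subsystem, and every variety has finitely many maximal T-prime subvarieties. The identities need not be multilinear or homogeneous. The proof realizes T-prime varieties in symmetric tensor categories, and shows that all identities of a limit of such varieties hold simultaneously in almost every term.
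\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $C$ is a commutative ring with 1, and algebras are associative $C$-algebras, possibly without 1. We write $C\{x\}$ for the free algebra on \emph{countably many} indeterminates. A \textbf{T-ideal} is an ideal stable under all endomorphisms, and $\langle\Gamma\rangle$ is the T-ideal generated by a set $\Gamma$. A proper T-ideal $P$ is \textbf{T-prime} if $\CI\CJ\subseteq P$ implies $\CI\subseteq P$ or $\CJ\subseteq P$, for T-ideals $\CI,\CJ$. The \textbf{T-radical} of a T-ideal $\CI$ is
$$\sqrt{\CI}=\{f:\ \langle f\rangle^m\subseteq \CI\text{ for some }m\},$$
and $\CI$ is \textbf{T-semiprime} if $\CI=\sqrt\CI$.

Over a field of characteristic 0, Kemer \cite{K1} proved that all T-ideals are finitely based, and classified the T-prime ones. In finitely many variables, the finite basis property holds over infinite fields \cite{K2}, and indeed over every commutative Noetherian ring. The last result is due to Belov \cite{B3}. Belov-Kanel, Rowen and Vishne \cite{BRV} gave a full proof, and deduced that in finite rank the T-radical is a finite intersection of T-prime T-ideals. In infinitely many variables, Belov, Grishin and Shchigolev \cite{B1,G,Sh} found counterexamples in positive characteristic; see \cite{Dre} for a recent survey.

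The purpose of this paper is to prove the finite basis theorem that survives in infinitely many variables.

\begin{thm}\label{main}
Let $C$ be a commutative Noetherian ring.
\begin{enumerate}
\item $C\{x\}$ satisfies the ascending chain condition (ACC) on T-semiprime T-ideals.
\item Every set $\Gamma\subseteq C\{x\}$ has a finite subset $\Gamma_0$ such that each $f\in\Gamma$ generates a nilpotent T-ideal modulo $\langle\Gamma_0\rangle$.
\item The T-radical of any T-ideal is the intersection of finitely many T-prime T-ideals.
\end{enumerate}
\end{thm}

We know of no earlier proof of these assertions for a field of positive characteristic, or for $\Z$. The theorem is the analog for identities of the Ritt--Raudenbush basis theorem in differential algebra, and of the topological Noetherianity theorems of Draisma \cite{Dra} and Snowden \cite{Sn}. Those results do not apply here. Draisma's theorem concerns points with values in fields, and Snowden's is in characteristic 0.

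Nor does the affine theorem apply, since T-prime varieties can be invisible in finite rank. For example, the identities $[x_1,x_2]$ and $x_1^p$ define a locally nilpotent T-prime variety in characteristic $p$. Razmyslov \cite{Ra} found subtler examples, and Kemer \cite{K4,K5} developed their theory, determining the multilinear identities of the T-prime subvarieties of the variety of $2\times2$ matrices.

Let us indicate how the approach differs from Kemer's. In characteristic~0, a T-prime variety comes from a simple superalgebra. In characteristic $p$ we replace superspaces by a symmetric tensor category, which we construct from the variety in \S\ref{prime}. A related connection between tensor categories and ideals of the group algebra of the infinite symmetric group is studied by Coulembier \cite{C1,C2}. We do not classify the T-prime varieties. Instead we prove that \emph{a limit of T-prime T-ideals along an ultrafilter is contained in almost all of them} (Theorem~\ref{limit}). Each identity of the limit holds in almost every term by definition. The issue is to treat all identities at once.

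This is done in two stages. In \S\ref{struct} we show that the relevant part of the limit category is an extension of a Tannakian category by a finite one. In \S\ref{persist} we use this to encode its identities in finitely generated modules over a Noetherian ring with an action of a reductive group. Tensoring with a single Steinberg module removes all cohomological obstructions to transferring these identities to the terms of the sequence. Finite symmetric tensor categories were recently shown to fiber over the higher Verlinde categories of \cite{BEO}, cf.~\cite{CF,OA}, but we do not need this result.

The exponent of nilpotence in Theorem~\ref{main}(2) is allowed to depend on $f$. We do not decide whether it can be bounded, that is, whether $\sqrt\CI/\CI$ is always nilpotent.

\section{Preliminary material}

We write $\alt_j=\sum_{\sigma\in S_j}\sgn(\sigma)\sigma$. A multilinear polynomial is \textbf{$j$-alternating} if it has the form $\alt_jg$, where $S_j$ permutes $j$ of its variables. We use repeatedly the formula
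\begin{equation}\label{cramer}
\alt_{j+1}=\Bigl(1-\sum_{l=1}^j(0\ l)\Bigr)\alt_j,
\end{equation}
where $S_{j+1}$ permutes $0,1,\dots,j$. When the left side vanishes, this is Cramer's rule.

\subsection{T-prime T-ideals}

\begin{lem}\label{rad}
\begin{enumerate}
\item A proper T-ideal $P$ is T-prime iff $fyg\notin P$ whenever $f,g\notin P$ involve disjoint variables and $y$ is a new variable.
\item $\sqrt\CI$ is the intersection of the T-prime T-ideals containing $\CI$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $fyg\in P$, then $\langle f\rangle C\{x\}\langle g\rangle\subseteq P$. Conversely, $fyg\in\langle f\rangle\langle g\rangle$.

(2) One inclusion is clear. Each $\langle f\rangle^m$ is finitely based, by the products of $m$ copies of $f$ in disjoint variables, with new variables in some of the gaps. Hence, if $f\notin\sqrt\CI$, Zorn's lemma gives a T-ideal containing $\CI$ which is maximal with respect to containing no $\langle f\rangle^m$. It is T-prime.
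\end{proof}

\begin{rem}\label{PI}
Let $P$ be T-prime. By Lemma~\ref{rad}, $\mathfrak c(P)=\{c\in C: cx_1\in P\}$ is a prime ideal, and $C\{x\}/P$ is torsionfree over $C/\mathfrak c(P)$. The \textbf{characteristic} of $P$ is that of $C/\mathfrak c(P)$.

We say that $P$ is \textbf{PI} if $P\ne\mathfrak c(P)C\{x\}$. Then linearization shows that $C\{x\}/P$ embeds in a PI-algebra over the fraction field of $C/\mathfrak c(P)$. By Regev's exponential bound on codimensions \cite{Re}, $P$ contains a \textbf{sparse identity}
\begin{equation}\label{sparse}
\sum_{\sigma\in S_N}\alpha_\sigma\, x_{\sigma(1)}y_1x_{\sigma(2)}\cdots y_{N-1}x_{\sigma(N)},
\end{equation}
with some $\alpha_\sigma\notin\mathfrak c(P)$.

Kemer \cite{K3} proved that every PI-algebra over a field of positive characteristic satisfies all multilinear identities of some matrix algebra. So if $P$ is PI of positive characteristic, it contains all $j$-alternating multilinear polynomials for large $j$.
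\end{rem}

\subsection{Tensor categories}

A \textbf{$\ot$-category} is an abelian symmetric monoidal category whose tensor product is additive and right exact. It is a \textbf{tensor category} if the unit $\one$ is simple and every object has a dual. A \textbf{tensor functor} is an exact symmetric monoidal functor.

We recall the basic properties of a tensor category $\V$, cf.~\cite{D1}. The ring $\End(\one)$ is a field, whose characteristic is called that of $\V$. Tensoring with a nonzero object is exact and faithful, also on the ind-completion $\Ind\V$. Tensor functors between tensor categories are faithful. We write $s\V$ for the category of $\Z/2$-graded objects of $\V$ with the Koszul sign rule, and $\bar\one$ for the unit placed in odd degree.

\begin{defn}
The \textbf{rank} of an object $Y$ is the supremum of those $j$ for which $\alt_j\neq0$ on $Y^{\ot j}$. A tensor category has \textbf{finite rank} if each of its objects does.
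\end{defn}

In a $\ot$-category with simple unit, finiteness of rank is clearly preserved by direct sums and duals. It is also preserved by tensor products. Indeed, over a field $k$, the kernel of $kS_N\to\End((k^n)^{\ot N})$ is generated by $\alt_{n+1}$ \cite{DP}. Hence the diagonal image of $\alt_{mn+1}$ in $k[S_{mn+1}\times S_{mn+1}]$ lies in the ideal generated by $\alt_{m+1}\ot1$ and $1\ot\alt_{n+1}$. In a tensor category the length of an object is at most its rank, as one sees on the associated graded object of a filtration.

The next proposition is our source of tensor categories. For a construction with a similar purpose in characteristic 0, see O'Sullivan \cite{OS}.

\begin{lem}\label{dual}
In a $\ot$-category with simple unit, suppose given $\lambda\colon Q\ot Y\to\one$, $\psi\colon H\to Y\ot Q$, and a nonzero $\delta\colon H\to\one$, such that $(1_Y\ot\lambda)(\psi\ot1_Y)=\delta\ot1_Y$. Then $Y$ has a dual.
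\end{lem}
\begin{proof}
Replace $Q$ by the cokernel of
$$(\lambda\ot1_Q)(1_Q\ot\psi)-1_Q\ot\delta\colon\ Q\ot H\to Q.$$
The hypothesis shows that $\lambda$ descends to it. Now $(1\ot\lambda\ot1)(\psi\ot\psi)$ equals both $\delta\ot\psi$ and $\psi\ot\delta$. Restrict this equality to $\ker\delta\ot H$. Since $\delta$ is epic, we find that $\psi$ vanishes on $\ker\delta$. So $\psi$ induces a morphism $\one\to Y\ot Q$, which satisfies the two duality axioms with $\lambda$.
\end{proof}

\begin{prop}\label{exist}
In a $\ot$-category with simple unit, the dualizable objects of finite rank are closed under subquotients. Hence they form a tensor category.
\end{prop}
\begin{proof}
Let $Y$ be such an object, and $\iota\colon Y'\to Y$ a nonzero subobject. Take $j$ maximal with $\alt_j\iota^{\ot j}\ne0$. Transposing this morphism gives a nonzero $\delta\colon H\to\one$, where $H=Y'^{\ot j}\ot (Y^*)^{\ot j}$.

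Expand $\alt_{j+1}\iota^{\ot(j+1)}=0$ by \eqref{cramer}. In each term whose permutation moves $0$, the input in position $0$ and the output in position $0$ pass through different copies of $\iota$. Therefore $\iota\ot\delta=\iota\rho\,(\iota\ot1_H)$ for some $\rho\colon Y\ot H\to Y'$. Cancelling $\iota$ gives $\rho(\iota\ot1_H)=1\ot\delta$, so Lemma~\ref{dual} applies to $Y'$, with $Q=Y^*$.

Next, $1\ot\delta-\iota\rho$ induces a morphism $(Y/Y')\ot H\to Y$ whose composite with $Y\to Y/Y'$ is $1\ot\delta$. So Lemma~\ref{dual} applies to $Y/Y'$, with $Q=Y^*\ot H$. Dualizable objects are flat, so the ranks of $Y'$ and $Y/Y'$ are at most that of $Y$.
\end{proof}

\begin{cor}\label{ext}
Let $\V$ be a tensor category of finite rank. Every nonzero commutative algebra in $\Ind\V$ has a simple quotient $\mathcal B$, and $Y\mapsto\mathcal B\ot Y$ is a tensor functor from $\V$ to the tensor category of dualizable $\mathcal B$-modules of finite rank.
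\end{cor}

\subsection{Tilting modules}

Let $k$ be $\Fp$ or $\Z[1/m]$, and let $G$ be a finite product of general linear group schemes over $k$. All $G$-modules are rational. The \textbf{tilting modules} are the direct summands of finite sums of tensor products of exterior powers of the standard modules and inverse determinants. They form a category $\Tilt G$, closed under tensor products and duals. We quote the following from \cite{DP}, \cite{Do} and \cite[II.B, II.E]{J}.
\begin{itemize}
\item $\Ext^j_G(T,T')=0$ for $j>0$ and tilting modules $T,T'$.
\item Over $\Fp$, the functor $K^b(\Tilt G)\to D^b(\Rep G)$ is an equivalence.
\item Over $\Fp$, if $V$ is the standard $\GL_n$-module and $n\ge N$, then $\End_G(V^{\ot N})=\Fp S_N$. Every $\GL_n$-map between tensor products of exterior powers of $V$ is the restriction of such a map for $\GL_{n+1}$.
\end{itemize}

\begin{lem}\label{stein}
Fix a finite set of weights, and call a $G$-module \textbf{bounded} if its weights lie in this set. After replacing $m$ by a multiple, if $k=\Z[1/m]$, there is a nonzero tilting module $\St$ with the following properties:
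\begin{enumerate}
\item $\St\ot M$ and $\St\ot M^*$ are tilting, for every bounded $M$ which is $k$-free of finite rank.
\item $\Ext^j_G(\St\ot T,M)=0$ for all bounded $M$, all tilting $T$, and $j>0$.
\end{enumerate}
Over $\Fp$, one can take the Steinberg module $\St_u$ for any large $u$.
\end{lem}
\begin{proof}
Over $\Fp$, the module $\St_u\ot M$ is induced from a module of a Borel subgroup, all of whose weights are dominant when $u$ is large. By Kempf's theorem it has a good filtration. So does its dual, whence it is tilting. The same applies to $M^*$. This gives (2) for finite dimensional $M$, and then in general by direct limits.

Over $\Z[1/m]$, take $\St=k$. Up to a twist by determinants, the bounded modules are modules over a fixed Schur algebra, which is a product of matrix rings when $m$ is sufficiently divisible. They are then sums of modules $T'\ot M'$, with $T'$ tilting and $M'$ trivial, and both assertions follow.
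\end{proof}

In particular, a $G$-module $M$ which is $k$-free of finite rank is a quotient of the tilting module $\St^*\ot\St\ot M$, for a suitable choice of $\St$ and $m$.

The next lemma is a form of the calculus of alternating powers in \cite{CEO}.

\begin{lem}\label{functor}
Let $X$ have rank $n$ in a tensor category $\V$ of characteristic $p>0$. There is an additive symmetric monoidal functor $\Tilt\GL_n\to\V$, sending $\bigwedge^jV$ to $\alt_jX^{\ot j}$ and $V$ to $X$.
\end{lem}
\begin{proof}
For a composition $\mu$ of $N$, let $\alt_\mu\in\Fp S_N$ be the corresponding product of antisymmetrizers. Given a $G$-map $\phi\colon\alt_\mu V^{\ot N}\to\alt_\nu V^{\ot N}$, we claim that $\phi\alt_\mu$ is given by some
$$b\in\alt_\nu\Fp S_N\cap\Fp S_N\alt_\mu.$$
We may assume that $n\ge N$. Then $\phi\alt_\mu\in\Fp S_N$, and the claim follows on restricting to the multilinear weight space, since $\Fp S_N$ is self-injective.

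The element $b$ defines a morphism $\alt_\mu X^{\ot N}\to\alt_\nu X^{\ot N}$. This depends only on $\phi$, since $b$ is unique modulo the ideal generated by $\alt_{n+1}$. The construction respects composition, tensor products and the symmetry, and extends to direct summands.

Finally, $Y=\alt_nX^{\ot n}$ is nonzero, and its self-symmetry is the identity. So $Y\ot Y^*$ is a summand of $\one$, and $Y$ is invertible. Thus the functor extends to the inverse determinant.
\end{proof}

\section{The tensor category of a T-prime T-ideal}\label{prime}

In this section $P$ is T-prime and PI, of characteristic $p>0$, and $R=C\{x\}/P$.

\subsection{Central polynomials}

The stability of T-prime varieties and the existence of central polynomials are known from work of Kemer and Belov, cf.~\cite{K4,B2}. We prove the form that we need, by the method of Razmyslov and Zubrilin \cite{Ra,Zu}.

Let $n$ be maximal such that some $n$-alternating multilinear polynomial $g(x_1,\dots,x_n;\dots)$ is not in $P$. Multiplying by new variables, we may assume that no monomial of $g$ begins or ends with one of $x_1,\dots,x_n$. By \eqref{cramer},
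\begin{equation}\label{cr2}
g\,u\,z\,v\equiv\sum_{l=1}^n g|_{x_l\mapsto z}\;u\,x_l\,v \pmod P,
\end{equation}
where $u$ and $v$ may be omitted.

\begin{lem}\label{move}
Let $\sum t_1\ot\dots\ot t_r\in C\{x\}^{\ot r}$, and let the $y_j$ be new variables. If $\sum t_1y_1t_2\cdots y_{r-1}t_r\in P$, then $\sum t_{\sigma(1)}y_1\cdots y_{r-1}t_{\sigma(r)}\in P$ for every $\sigma\in S_r$.
\end{lem}
\begin{proof}
Multiply the second sum on the left by $g_1u_1\cdots g_ru_r$, where the $g_j$ are copies of $g$ and all variables are new. Use \eqref{cr2} to move each $t_j$ into $g_j$. The result is a sum of consequences of the first sum, and so lies in $P$. Conclude by Lemma~\ref{rad}(1).
\end{proof}

\begin{lem}\label{central}
There is an $n$-alternating multilinear polynomial $\zeta\notin P$ whose values in $R$ are central.
\end{lem}
\begin{proof}
For each $l$ write $g=\sum_\beta a_{l\beta}x_lb_{l\beta}$, and put
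$$\zeta=\sum_{l,\beta}x_l\,w\,b_{l\beta}\,u\,a_{l\beta}.$$
This rearrangement of monomials commutes with $S_n$, so $\zeta$ is $n$-alternating. By \eqref{cr2}, $\sum a_{l\beta}zb_{l\beta}ux_l\equiv guz\not\equiv0$. Hence $\zeta\notin P$, by Lemma~\ref{move}.

The substitutions $z\mapsto yz$ and $u\mapsto uy$ have the same effect on $guz$, so
$$\sum (a_{l\beta}y)\,z\,b_{l\beta}\,u\,x_l\equiv\sum a_{l\beta}\,z\,b_{l\beta}\,u\,(yx_l).$$
Reversing the order of the three factors by Lemma~\ref{move} gives $\zeta y\equiv y\zeta$.
\end{proof}

\subsection{Identities in a tensor category}

An algebra in a tensor category has a natural notion of multilinear identity. To handle arbitrary identities, we also specify a closed subscheme over which the variables range.

\begin{defn}\label{ident}
Let $A$ be an algebra in a $C$-linear tensor category. Put $\hat A=\one\oplus A$ and $X=\hat A^*$. Let $\CS=\bigoplus_d\CS^d$ be a graded quotient algebra of $\Sym X$, with $\CS^0=\one$.

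Given $f(x_1,\dots,x_N)$ of degree $d$, define $f^\sharp\colon(\hat A^{\ot d})^{\ot N}\to A\subset\hat A$ as follows. For a monomial of degree $d_j$ in $x_j$, project the first $d_j$ factors of the $j$-th block onto $A$, and its other factors onto $\one$. Then permute and multiply as the monomial prescribes. Extend by linearity. We say that $f$ is an \textbf{identity of} $(A,\CS)$ if the composite
$$X\xrightarrow{\ (f^\sharp)^*\ }X^{\ot dN}\longrightarrow(\CS^d)^{\ot N}$$
is zero.
\end{defn}

\begin{rem}\label{four}
Every $(f^\sharp)^*$ is obtained by composition, tensor products and $C$-linear combinations from identity morphisms and four fixed morphisms between tensor powers of $X$. These are the symmetry and the duals of $\hat A\to\one$, of the projector onto $A$, and of the multiplication of $A$, extended by zero to $\hat A$.
\end{rem}

\begin{thm}\label{point}
There are a $C$-linear tensor category of finite rank and characteristic $p$, and a pair $(A,\CS)$ in it, whose set of identities is $P$. If $P$ contains the polynomial \eqref{sparse}, then the corresponding linear combination of permutations is zero on $A^{\ot N}$.
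\end{thm}
\begin{proof}
Let $D\subseteq\End_C(R)$ be the commutative ring generated by $C$ and the multiplications by central elements. The group $\Sigma$ of permutations of the variables acts on $R$ and $D$.

A nonzero $\Sigma$-stable ideal $\mathfrak d$ of $D$ annihilates no nonzero $r\in R$. Indeed, we can choose $a\in\mathfrak d$ and $r'\in R$ such that $ar'$ is nonzero and involves no variable of $r$. Then $r'y(ar)=(ar')yr\ne0$. In particular, products of nonzero $\Sigma$-stable ideals are nonzero.

Let $\CM$ be the category of $\Sigma$-equivariant $D$-modules (of bounded cardinality), modulo the Serre subcategory of modules with nonzero annihilator. If $\mathfrak d$ kills the kernel and cokernel of a map, then $\mathfrak d^2$ does so for its tensor product with any identity map. So $\ot_D$ makes $\CM$ a $\ot$-category, and its unit $D$ is simple. Let $A$ be the image of $R$ in $\CM$.

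Formula \eqref{cramer} gives the following identity of $R$:
\begin{equation}\label{cr3}
\zeta(x_1,\dots,x_n;\dots)\,z=\sum_l(-1)^{l-1}\zeta(z,x_1,\dots,\widehat{x_l},\dots,x_n;\dots)\,x_l.
\end{equation}
Thus Lemma~\ref{dual} applies to $A$, with $H=A^{\ot\deg\zeta}$, $Q=A^{\ot(\deg\zeta-1)}$, and both $\delta$ and $\lambda$ given by $\zeta$. So $A$ has a dual.

Suppose that \eqref{sparse} lies in $P$. Then, for all $r_j\in R$ and all tuples $\mathbf q_j$ in $R$,
$$\sum_\sigma\alpha_\sigma\,\zeta(r_{\sigma(1)},\mathbf q_1)\,y_1\cdots y_{N-1}\,\zeta(r_{\sigma(N)},\mathbf q_N)=0.$$
The $y_j$ can be deleted, by centrality and Lemma~\ref{rad}. By \eqref{cr3}, the tensor $\sum\alpha_\sigma r_{\sigma(1)}\ot\dots\ot r_{\sigma(N)}$ is therefore killed by every product of $N$ values of $\zeta$. This proves the last assertion. In particular $A$ has rank at most $n$, and lies in the tensor category of Proposition~\ref{exist}.

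Let $W^d\subseteq(D\oplus R)^{\ot d}$ be the submodule generated by the elements $(1,x_j)^{\ot d}$, $j\ge1$. It consists of symmetric tensors, and $W^{d+e}$ lies in the image of $W^d\ot W^e$. Hence $\CS=\bigoplus(W^d)^*$ is a graded quotient algebra of $\Sym X$. The image of $(W^d)^{\ot N}$ under $f^\sharp$ is the submodule of $R$ generated by all $f(x_{j_1},\dots,x_{j_N})$. It is zero in $\CM$ iff it is zero in $R$, that is, iff $f\in P$.
\end{proof}

\section{The structure of objects of finite rank}\label{struct}

\begin{defn}\label{tame}
An object $X$ of a tensor category $\V$ is \textbf{tame} if the following data exist. First, $X$ lies in a full subcategory $\V_0$ containing $\one$ and closed under sums, tensor products, duals and subquotients. Second, there is a tensor functor $\omega\colon\V_0\to\CF$ to a tensor category whose objects have finite length. Call $Y\in\V_0$ \textbf{classical} if $\omega Y$ is \textbf{trivial}, i.e., a sum of copies of $\one$. We require:
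\begin{enumerate}
\item Each $Y\in\V_0$ has a subobject $Y^{\rm cl}$ such that $\omega Y^{\rm cl}$ is the largest trivial subobject of $\omega Y$.
\item There is $Z\in\V_0$ such that $\omega Z$ is a projective generator of $\CF$.
\item There are a classical object $E$ and a morphism $E\to\Sym^qX$, with $q\geq 1$, making $\Sym X$ a finitely generated $\Sym E$-module.
\end{enumerate}
\end{defn}

The example to keep in mind is restriction from an algebraic group to a Frobenius kernel. There $Z$ is built from a Steinberg module, and $E$ is a Frobenius twist of $X$.

\begin{thm}\label{tamep}
If $X$ has finite rank in a tensor category $\V$ of characteristic $p>0$, then $X$ is tame in $s\V$.
\end{thm}
\begin{proof}
By Proposition~\ref{exist} we may assume that $\V$ has finite rank. So does $s\V$, since $\alt_p=0$ on $\bar\one^{\ot p}$. Let $n$ be the rank of $X$, and $G=\GL_n$ over $\Fp$. Lemma~\ref{functor} gives a functor
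$$D^b(\Rep G)\simeq K^b(\Tilt G)\to K^b(\V).$$
Taking total cohomology yields a symmetric monoidal functor $\Omega\colon\Rep G\to s\V$, with $\Omega V=X$. It sends short exact sequences to sequences which are exact in the middle. Let $\V_0$ consist of the subquotients of the objects $\Omega M$.

{\it Step 1. $\Omega$ is exact on high Frobenius twists.}
The Grothendieck ring of $\V$ is nonzero and torsionfree, so it maps to an algebraically closed field of characteristic 0. Composing with the Euler characteristic of $\Omega$ gives a homomorphism on the character ring of $G$. This is evaluation at some point $(t_1,\dots,t_n)$ of the diagonal torus. Choose $q=p^s$ such that no ratio $t_a^q/t_b^q$ is a nontrivial root of unity of $p$-power order.

Put $\Omega'(M)=\Omega(M^{(s)})$, where $M^{(s)}$ is the $s$-th Frobenius twist. The character
$$\prod_{a<b}\frac{z_a^{p^u}-z_b^{p^u}}{z_a-z_b}$$
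of $\St_u$ does not vanish at $(t_1^q,\dots,t_n^q)$. Hence $\Omega'(\St_u)\ne0$ for all $u$. By Lemma~\ref{stein}, every short exact sequence splits after tensoring with some $\St_u$. It follows that $\Omega'$ is exact.

Thus $\Omega'(\Fp[G])$ is a nonzero commutative algebra in $\Ind\V_0$. Let $\mathcal B$ be a simple quotient, and $\omega Y=\mathcal B\ot Y$. Let $\CF$ be the tensor category of subquotients of the $\mathcal B$-modules $\omega Y$, cf.~Corollary~\ref{ext}. Each $\Omega'M$ is classical, since $\Fp[G]\ot M$ is a free equivariant $\Fp[G]$-module.

A morphism $\omega Y\to\one$ is the same as a morphism $Y\to\mathcal B$, and the image of the latter is classical. So the largest trivial quotient of $\omega Y$ comes from a quotient of $Y$. Dualizing gives (1).

{\it Step 2. $\CF$ has a nonzero projective object.}
Consider the socle series of a $G$-module with respect to the Frobenius kernel $G_s$. Its length is bounded, and its factors are sums of modules $L\ot M^{(s)}$, with $L$ in a fixed finite set of simple modules \cite[II.3.16]{J}. Apply $\omega\Omega$. We see that every object of $\CF$ has a filtration of bounded length, whose factors are subquotients of sums of the finitely many objects $\omega\Omega L$. So $\CF$ has finitely many simple objects, and its Loewy lengths are bounded.

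Now we adapt an argument from the theory of Hopf algebras with integral, cf.~\cite{Rad}. A nonzero injective object of $\Ind\CF$ has finite Loewy length, and hence a simple quotient. Tensoring with the dual of that quotient, we obtain an injective $I$ and a nonzero $\phi\colon I\to\one$.

For any epimorphism $Y\to\one$ in $\CF$, the epimorphism $I\ot Y\to I$ has injective kernel, and so splits. The composite $I\to I\ot Y\xrightarrow{\phi\ot1}Y$ lifts $\phi$. Restricting $\phi$, we get an object $W\in\CF$ with a nonzero morphism $\delta\colon W\to\one$ which lifts along every epimorphism onto $\one$. Take such a $W$ of minimal length.

Given an epimorphism $W'\to W$, lift $\delta$ to $W'$. This gives a composite $\theta\colon W\to W'\to W$ with $\delta\theta=\delta$. By minimality $\theta$ is onto, and hence invertible. Thus $W$ is projective.

{\it Step 3. Proof of (2).}
The projective objects of a tensor category form a tensor ideal. Since $W^*$ is a summand of $W^*\ot W\ot W^*$, they are closed under duals, and so are injective. Hence $\omega Y=W\oplus Y'$ for some $Y\in\V_0$ and $Y'\in\CF$.

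For $Q\in\CF$, the $S_N$-object $Q^{\ot N}$ has a filtration with factors $L\ot Q_L$, where the $L$ are simple $\Fp S_N$-modules. Let $\Phi_N(Q)$ be the set of those $L$ which occur. Then $\Phi_N(Q\oplus Q')$ consists of the composition factors of the modules induced from $L\boxtimes L'$, for $L\in\Phi_j(Q)$ and $L'\in\Phi_{N-j}(Q')$.

Suppose that $\Phi_N(W\oplus Y')=\Phi_N(Y')$ for all $N$. By iteration, $\Phi_N(Y')=\Phi_N(W^{\oplus N}\oplus Y')$, and this set contains all simple modules. So $\alt_{r+1}$ kills every simple $S_N$-module for $N>r$, where $r$ is the rank of $Y'$. This is false for the Specht module of a $p$-core with more than $r$ rows.

Therefore some idempotent $e\in\Fp S_N$ kills $Y'^{\ot N}$ but not $(\omega Y)^{\ot N}$. Put $Z_1=eY^{\ot N}$. Then $\omega Z_1$ is nonzero, and is a summand of a sum of tensor products involving $W$. So it is projective. Choose $Y_0\in\V_0$ such that every simple object of $\CF$ occurs in $\omega Y_0$. Then $Z=Z_1\ot Z_1^*\ot Y_0$ satisfies (2).

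{\it Step 4. Proof of (3).}
Let $E=\Omega'V$. Finitely generated $\Sym E$-modules are Noetherian, since the exact faithful functor $\Hom_\CF(\omega Z,\omega(-))$ takes them to finitely generated modules over a polynomial ring.

As an equivariant module over the subalgebra $(\Sym V)^{(s)}$ of $q$-th powers, $\Sym V$ has a finite filtration with factors $(\Sym V)^{(s)}\ot M_j$, where $\dim M_j<\infty$. Hence $\Omega(\Sym V)$ is finitely generated over $\Omega'(\Sym V)=\Sym E$.

Finally, $\Sym^dV$ has a finite left resolution by sums of tensor products of exterior powers, ending in
$$\textstyle\bigoplus_j V^{\ot j}\ot\bigwedge^2V\ot V^{\ot(d-j-2)}\to V^{\ot d}.$$
So $\Omega(\Sym V)$ lives in cohomological degrees $\le0$, and its part of degree 0 is $\Sym X$. Thus $\Sym X$ is a quotient algebra of $\Omega(\Sym V)$, and (3) follows.
\end{proof}

\begin{rem}\label{tame0}
Suppose instead that $\V$ has characteristic 0, and that $X=E_0\oplus(\bar\one\ot E_1)$ in $s\V$, where $E_0$ and $E_1$ have finite rank. Then $X$ is again tame. Indeed, by \cite[7.1]{D1}, the tensor category $\mathcal E$ generated by $E_0,E_1$ has a fiber functor over some field $K$. Take $\V_0=\mathcal E\oplus(\bar\one\ot\mathcal E)$, and let $\CF$ be the category of finite dimensional superspaces over $K$. Then $Z=\one\oplus\bar\one$ and $E=E_0$ are as required, with $q=1$.
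\end{rem}

\section{Passing from an ultraproduct to its factors}\label{persist}

Fix an ultrafilter on a set of indices $i$. The phrase \textbf{almost all} refers to this ultrafilter. Let $C$ be a Noetherian integral domain, and let $\V_i$ be $C$-linear tensor categories of positive characteristics $p_i$.

Their \textbf{ultraproduct} $\V$ has as objects the families $Y=(Y_i)$. Its morphisms are the families of morphisms, two families being identified if they agree for almost all $i$. Kernels, cokernels and tensor products are computed componentwise, so $\V$ is a tensor category. We assume that $C\to\End_\V(\one)$ is injective.

Let $X=(X_i)$ be an object, and fix finitely many morphisms $\gamma=(\gamma_i)$ between tensor powers of $X$. An \textbf{expression} is formed from these morphisms and identity morphisms by composition, tensor products and $C$-linear combinations. It can be evaluated in $\V$ and in each $\V_i$. Let $\CS_i$ be a graded quotient algebra of $\Sym X_i$ with $\CS_i^0=\one$, and put $\CS^d=(\CS_i^d)$.

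\begin{thm}[Transfer Theorem]\label{transfer}
Suppose $X$ is tame. Then almost all $i$ have the following property. For all $d,N$ and every expression $g\colon X\to X^{\ot dN}$, if the composite $X\to(\CS^d)^{\ot N}$ is zero in $\V$, then the composite $X_i\to(\CS_i^d)^{\ot N}$ is zero in $\V_i$.
\end{thm}

The main difficulty is that classical objects need not have classical components. For example, the standard generators of the categories $\mathrm{Ver}_{p^i}$ of \cite{BEO} converge to a classical object of dimension 2, but each of them has vanishing high symmetric powers. So we cannot choose bases in the $\V_i$, and every construction has to be equivariant.

\subsection{Passage to bimodules}

Take $\V_0,\omega,Z,E,q$ as in Definition~\ref{tame}, and put $K=\End_\CF(\one)$. We identify trivial objects of $\CF$ with vector spaces over $K$. Write $\uEnd Z$ for the algebra $Z\ot Z^*$. For $Y\in\V_0$ put
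$$[Y]=(\uEnd Z\ot Y)^{\rm cl},\qquad\text{so that}\qquad\omega[Y]=\Hom_\CF(\omega Z,\omega Z\ot\omega Y).$$
Multiplication in $\uEnd Z$ gives products $[Y]\ot[Y']\to[Y\ot Y']$.

The finite dimensional $K$-algebra $\Lambda=\omega[\one]$ is self-injective, since the projective objects of $\CF$ are injective. Since $\omega Z$ is a projective generator, and projectives form a tensor ideal, we have:
\begin{itemize}
\item $Y\mapsto\omega[Y]$ is an exact functor to $\Lambda$-bimodules which are projective on each side.
\item The products induce isomorphisms $\omega[Y]\ot_\Lambda\omega[Y']\cong\omega[Y\ot Y']$.
\item The evaluation $[X]\ot Z\to Z\ot X$ is epic.
\end{itemize}

The graded algebra $B=\bigoplus_d B^d$, where $B^d=\omega[\CS^d]$, is generated in degrees 0 and 1. It is a finite module over the polynomial ring $\Sym\omega E$, which acts centrally. Hence we can choose $d_1>q$ such that $B$ is defined by its multiplication table in degrees $\le d_1$, and such that the Koszul complex
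\begin{equation}\label{kos}
\textstyle\cdots\to\bigwedge^2\omega E\ot B^{d-2q}\to\omega E\ot B^{d-q}\to B^d\to0
\end{equation}
is exact for all $d\ge d_1$. We also require that the morphisms $\gamma$ involve no tensor power of $X$ beyond the $d_1$-th.

The \textbf{basic objects} are $E$, $[X^{\ot d}]$ and $[\CS^d]$, for $0\le d\le d_1$, with $[\one]$ listed once. The \textbf{basic morphisms} are the unit of $[\one]$, the products of total degree $\le d_1$ in each of the two graded families, the $[\gamma]$, and the morphisms $[X]\to[\CS^1]$ and $E\to[\CS^q]$.

\subsection{A Noetherian model}

If $C$ has characteristic $p$, put $k=\Fp$. Otherwise put $k=\Z[1/m]$ and replace $C$ by $C[1/m]$. The integer $m$ will be enlarged finitely many times. This is harmless, since $p_i\nmid m$ for almost all $i$.

For each basic object $Y$, take a free $k$-module $V_Y$ with an isomorphism $K\ot V_Y\cong\omega Y$. Let $G=\prod_Y\GL(V_Y)$. For almost all $i$, the rank of $Y_i$ is $\dim\omega Y$. So Lemma~\ref{functor}, after reduction modulo $p_i$, gives symmetric monoidal functors
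$$\Psi_i\colon\Tilt G\to\V_i,\qquad V_Y\mapsto Y_i.$$
By their construction, $\Psi=(\Psi_i)$ takes classical values, and $\omega\Psi$ is the functor $K\ot-$.

Transpose each basic morphism to a morphism into $\one$, and take their sum together with $1_\one$. We obtain a tilting module $U$, having $k$ as a summand, and a morphism $\xi=(\xi_i)\colon\Psi(U)\to\one$. We also write $\xi$ for the resulting homomorphism $C\ot\Sym U\to K$.

Let $\CO$ be the quotient of $C\ot\Sym U$ by the largest $G$-stable ideal contained in $\ker\xi$. It is a Noetherian integral domain, since the orbit map embeds it in $K[G]$. No nonzero $G$-stable ideal of $\CO$ vanishes at $\xi$.

From now on, an \textbf{$\CO$-module} is finitely generated and $G$-equivariant, and its \textbf{fiber} is its tensor product with $K$ along $\xi$. Fitting ideals are $G$-stable, so every $\CO$-module is locally free near $\xi$. Thus taking fibers is exact, and a module with zero fiber is torsion.

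The modules $\CO\ot V_Y$ carry tautological maps whose fibers are the basic morphisms. These maps satisfy all the relations satisfied by their fibers. For $d\le d_1$, put
$$\BL=\CO\ot V_{[\one]},\qquad \BM^d=\CO\ot V_{[X^{\ot d}]},\qquad\BB^d=\CO\ot V_{[\CS^d]}.$$
Then $\BL$ is an algebra, and the other modules are $\BL$-bimodules. Let $\BB=\bigoplus_{d\ge0}\BB^d$ be the graded $\CO$-algebra defined by its multiplication table in degrees $\le d_1$. Its fiber is $B$.

\subsection{Specialization of the model}

For a $G$-module $M$, let $h_M=\Hom_G(-,M)$, a linear presheaf on $\Tilt G$. The presheaves form a $\ot$-category under Day convolution. The functor $M\mapsto h_M$ is lax monoidal, and commutes with directed unions and with tensoring by tilting modules. The functor $\Psi_i$ extends to a monoidal functor from presheaves to $\Ind\V_i$ which preserves colimits. We write $\Psi_i(M)$ for the image of $h_M$.

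Given a module $\St$ as in Lemma~\ref{stein}, call $M$ \textbf{acyclic} if $\Ext_G^j(\St\ot T,M)=0$ for all $j>0$ and all tilting $T$. For almost all $i$ we have $\Psi_i(\St)\ne0$. Then $\Psi_i$ is right exact on any short exact sequence with acyclic kernel, since $h$ is exact on the tensor product of that sequence with $\St^*$.

The use of Koszul complexes in the next proof is familiar from the theory of good filtrations, cf.~\cite{vdK}.

\begin{lem}\label{spec}
One can choose $\St$ such that $\CO$ is acyclic. For almost all $i$, the morphism $\xi_i$ extends to a $C$-algebra homomorphism $\Psi_i(\CO)\to\one$. If $\delta\colon H\to\CO$ is a nonzero $G$-map with $H$ tilting, then the induced morphism $\delta_i\colon\Psi_i(H)\to\one$ is nonzero for almost all $i$.
\end{lem}
\begin{proof}
Let $\CO^d$ be the image of $C\ot U^{\ot d}$ in $\CO$. These modules increase to $\CO$, and $\bigoplus\CO^d$ is a graded quotient of $C\ot\Sym U$. Its Koszul homology is finite over $C$. So the bounded complex
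\begin{equation}\label{kosO}
\textstyle\cdots\to\bigwedge^2U\ot\CO^{d-2}\to U\ot\CO^{d-1}\to\CO^d\to0
\end{equation}
is exact for all $d$ greater than some $d_0$. For $d\le d_0$, choose presentations
\begin{equation}\label{pres}
C\ot T^d\to C\ot U^{\ot d}\to\CO^d\to0
\end{equation}
with $T^d$ tilting. Apply Lemma~\ref{stein} to the weights occurring in \eqref{pres}, in $U\ot U$, and in the $\bigwedge^jU$.

Cokernels of injections between acyclic modules are acyclic. Acyclicity is also preserved by tensoring with a bounded $k$-free module $M$ of finite rank. Indeed, $T'=\St\ot M^*$ is tilting, and is a summand of $\St\ot(\St^*\ot T')$. By induction on $d$, all terms and kernels of \eqref{kosO} are acyclic. Hence so is $\CO$.

It follows that the presentations of $\CO^d$ given by \eqref{pres} and \eqref{kosO} stay exact under $\Hom_G(\St\ot T,-)$ and under $\Psi_i$. This remains true if we replace $\bigwedge^2U$ by its cover $U\ot U$.

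For $d\le d_0$, the morphism $\xi^{\ot d}$ kills $\Psi(T^d)$, as one checks after applying $\omega$. So, for almost all $i$, the morphism $\xi_i^{\ot d}$ descends to $\Psi_i(\CO^d)$ for all $d\le d_0$. For these $i$ it descends for every $d$, by induction using \eqref{kosO}, since $\xi_i\ot\xi_i$ is symmetric. Each $\Psi_i(\CO^d)$ is a quotient of $C\ot\Psi_i(U)^{\ot d}$, so the resulting morphisms are compatible with inclusions and products.

Finally, the composite $\St\ot\St^*\ot H\to H\to\CO$ lifts to some $C\ot U^{\ot d}$. Apply $\Psi$ to the lift, and compose with $\xi^{\ot d}$. Under $\omega$ this morphism is nonzero, because $\xi\delta\ne0$. Hence $\delta_i\ne0$ for almost all $i$.
\end{proof}

For $\delta$ as in the lemma, let $\mathsf D\subseteq\Spec\CO$ be the complement of the zero set of $\delta(H)$. It is $G$-stable and contains $\xi$. Replacing $\delta$ by its product $H\ot H'\to\CO$ with another such map, we can \textbf{shrink} $\mathsf D$ into any prescribed nonempty $G$-stable open set.

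For an $\CO$-module $N$, write $\delta^r\colon H^{\ot r}\ot N\to N$ for multiplication. We say that $N$ is a \textbf{$\delta$-retract} of $N'$ if some $\delta^r$ factors through $N'$.

\begin{lem}\label{delta}
One can choose $\delta$ such that $\St$ is a tensor factor of $H$, and:
\begin{enumerate}
\item For $d\le d_1$, the left $\BL$-modules $\BM^d$ and $\BB^d$ are $\delta$-retracts of modules $\BL\ot T$, with $T$ tilting.
\item Over $\mathsf D$, the products $(\BM^1)^{\ot_\BL d}\to\BM^d$ are isomorphisms for $d\le d_1$.
\item Over $\mathsf D$, the image of $V_E$ is central in $\BB$, and for all $d\ge d_1$ the complex
\begin{equation}\label{kosB}
\textstyle\cdots\to\bigwedge^2V_E\ot\BB^{d-2q}\to V_E\ot\BB^{d-q}\to\BB^d\to0
\end{equation}
is exact. Its terms and kernels are locally projective left $\BL$-modules.
\end{enumerate}
\end{lem}
\begin{proof}
Start with the evaluation $\St\ot\St^*\to k\subseteq\CO$.

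Let $N=\CO\ot V$ be one of the modules in (1), and let $\pi\colon\BL\ot V\to N$ be the action map. The pairs $(s,c)\in\Hom_\BL(N,\BL\ot V)\times\CO$ with $\pi s=c\cdot1_N$ form the kernel of a map of $\CO$-modules. The fiber of $N$ is $\Lambda$-projective, so by exactness there is such a pair with $c\neq0$. Cover the $G$-submodule generated by this pair by a tilting module $H'$, and multiply $\delta$ by the resulting map $H'\to\CO$. This gives (1). In particular, these modules are locally projective over $\mathsf D$.

The same argument applies to the right $\BL$-module $\Hom_\CO(\BL,\CO)$, since $\Lambda$ is self-injective. Consequently, locally on $\mathsf D$, every $\CO$-split injection from a finite projective left $\BL$-module is $\BL$-split.

The maps in (2) are bijective on fibers. The maps $\BB^1\ot\BB^{d-1}\to\BB^d$, for $d\le d_1$, and $V_E\ot\BB^{d_1-q}\to\BB^{d_1}$ are onto on fibers. Shrink $\mathsf D$ so that these statements hold over $\mathsf D$. Then $\BB$ is generated in degrees 0 and 1 over $\mathsf D$. Hence $V_E$ is central, and $\BB$ is finite over $\CO\ot\Sym V_E$ there. Its Koszul homology is thus confined to finitely many degrees. In degrees $\ge d_1$ it has zero fiber, by \eqref{kos}, so it vanishes after another shrinking.

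By generic freeness, $\BB$ is flat over a nonempty open set, and hence over the union of its $G$-translates. Shrink $\mathsf D$ into this union. Going through \eqref{kosB} from right to left shows that it is locally $\CO$-split. Going from left to right, and using induction on $d$, shows that it is locally $\BL$-split with projective terms.
\end{proof}

Fix this $\delta$, and discard the indices $i$ for which $\delta_i=0$ or the preceding constructions fail. Let $\CQ$ be the category of $\CO$-modules, modulo those which vanish on $\mathsf D$. For an $\CO$-module $N$, put
$$N_i=\Psi_i(N)\ot_{\Psi_i(\CO)}\one\in\Ind\V_i.$$
This functor is lax monoidal, and satisfies $\CO_i=\one$ and $(T\ot N)_i=\Psi_i(T)\ot N_i$ for tilting $T$. It takes the tautological maps to the $i$-th components of the basic morphisms. It takes $\delta^r$ to the epimorphism $\delta_i^{\ot r}\ot1$.

Call $N$ \textbf{$\delta$-acyclic} if, for some $r$, multiplication by $\delta^r$ is the zero map
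$$\Ext^j_G(T,N)\to\Ext^j_G(H^{\ot r}\ot T,N)$$
for all $j>0$ and all tilting $T$. This class contains $\CO$. It is closed under tensoring with tilting modules, under $\delta$-retracts, and under cokernels of injections.

\begin{lem}\label{rex}
The functor $N\mapsto N_i$ and the notion of $\delta$-acyclicity descend to $\CQ$. The functor is right exact on short exact sequences with $\delta$-acyclic kernel.
\end{lem}
\begin{proof}
Suppose that the kernel and cokernel of $\phi\colon N\to N'$ are killed by a power of $\delta$. Then, for some $r$, there is $\phi'\colon H^{\ot r}\ot N'\to N$ with
$$\phi\phi'=\delta^r,\qquad\phi'(1\ot\phi)=\delta^r.$$
Hence $N$ is $\delta$-acyclic iff $N'$ is. Moreover, the epimorphism $\delta_i^{\ot r}$ kills the kernel and cokernel of $\phi_i$, so $\phi_i$ is invertible. This proves the first assertion.

Our functor is $h$ followed by a right exact functor on presheaves of $h_\CO$-modules, and the argument just given applies to such presheaves. If $0\to N'\to N\to N''\to0$ is exact, then $h_N/h_{N'}\to h_{N''}$ is injective, with cokernel inside $\Ext^1_G(-,N')$. When $N'$ is $\delta$-acyclic, this cokernel is killed by a power of $\delta$. The second assertion follows.
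\end{proof}

\subsection{Admissible modules}

The following notion gives uniformity in the number of variables.

\begin{defn}
A left $\BL$-module $M$ in $\CQ$ is \textbf{admissible} if it is locally projective over $\mathsf D$ and has the following property. For every $\delta$-acyclic right $\BL$-module $N$, the module $N\ot_\BL M$ is $\delta$-acyclic, and the natural map
\begin{equation}\label{nu}
N_i\ot_{\BL_i}M_i\to(N\ot_\BL M)_i
\end{equation}
is invertible for all the remaining indices $i$.
\end{defn}

Taking $N=\BL$ shows that admissible modules are $\delta$-acyclic. The bimodules which are admissible on the left are clearly closed under $\ot_\BL$. On them, $M\mapsto M_i$ is a strong monoidal functor to $\BL_i$-bimodules.

\begin{lem}\label{adm}
The modules $\BM^d$ for $d\le d_1$, and $\BB^d$ for all $d$, are admissible. For $d\ge d_1$ there are exact sequences
\begin{equation}\label{kosi}
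\alt_2(E_i^{\ot2})\ot\BB_i^{d-2q}\to E_i\ot\BB^{d-q}_i\to\BB^d_i\to0.
\end{equation}
\end{lem}
\begin{proof}
The module $\BL$ is admissible, and admissibility is preserved by tensoring with a tilting module.

It is preserved by $\delta$-retracts. Indeed, let $J(M)$ be the kernel or the cokernel of \eqref{nu}. If $M$ is a $\delta$-retract of an admissible $M'$, then the epimorphism $\Psi_i(H)^{\ot r}\ot J(M)\to J(M)$ factors through $J(M')=0$. So Lemma~\ref{delta}(1) settles the degrees $d\le d_1$.

Next suppose that $0\to M'\to M\to M''\to0$ is exact, with $M',M$ admissible and $M''$ locally projective. The sequence stays exact under $N\ot_\BL-$, so $N\ot_\BL M''$ is $\delta$-acyclic. By Lemma~\ref{rex}, both sides of \eqref{nu} are right exact on the sequence. Hence $M''$ is admissible.

By induction on $d$, all terms and kernels of \eqref{kosB} are therefore admissible. Now \eqref{kosi} follows from Lemma~\ref{rex}.
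\end{proof}

\subsection{Proof of the Transfer Theorem}

The components of the inclusions $[Y]\subseteq\uEnd Z\ot Y$ are morphisms
$$\theta\colon\BM^d_i\to\uEnd Z_i\ot X_i^{\ot d},\qquad\theta\colon\BB^d_i\to\uEnd Z_i\ot\CS^d_i\qquad(d\le d_1).$$
We impose finitely many last conditions on $i$, each valid for almost all $i$:
\begin{itemize}
\item The morphisms $\theta$ are compatible with the basic morphisms. In particular, they are multiplicative in degrees $\le d_1$, and map $E_i$ into the central subobject $\one\ot\CS_i^q$.
\item $Z_i\ne0$, and the induced morphism $\BM^1_i\ot Z_i\to Z_i\ot X_i$ is epic.
\end{itemize}

By \eqref{kosi}, we can extend $\theta$ inductively to all $\BB_i^d$ by the rule $\theta(vb)=\theta(v)\theta(b)$, for $v$ in $E_i$. It is well defined because $\CS_i$ is commutative. Since $E_i$ is central on both sides, and $\BB_i^d=E_i\BB_i^{d-q}$ for $d\ge d_1$, induction shows that $\theta$ is a map of $\BL_i$-bimodules which respects the products $\BB_i^1\ot\BB_i^{d}\to\BB_i^{d+1}$.

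Consider the category of triples $(M,Y,\theta)$, where $M$ is an $\BL$-bimodule in $\CQ$ which is admissible on the left, $Y\in\V_i$, and $\theta\colon M_i\to\uEnd Z_i\ot Y$ is a bimodule map. Its morphisms are the pairs of morphisms compatible with $\theta$. By \eqref{nu} it is a $C$-linear monoidal category. It contains the objects
$$\mathbf X=(\BM^1,X_i,\theta),\qquad\mathbf S^d=(\BB^d,\CS^d_i,\theta).$$
By Lemma~\ref{delta}(2), each $\gamma$ defines a morphism between tensor powers of $\mathbf X$. By the previous paragraph, multiplication defines morphisms $\mathbf X^{\ot d}\to\mathbf S^d$.

Thus any expression $g$ as in the theorem defines a morphism $\mathbf X\to(\mathbf S^d)^{\ot N}$. This is a compatible pair
$$\tilde g\colon\BM^1\to(\BB^d)^{\ot_\BL N},\qquad g_i\colon X_i\to(\CS^d_i)^{\ot N}.$$
Suppose that the composite $X\to(\CS^d)^{\ot N}$ is zero in $\V$. Then $\tilde g$ has zero fiber, so its image is torsion. Its target is locally free over $\mathsf D$, so $\tilde g=0$ in $\CQ$. By compatibility, $1_{Z_i}\ot g_i$ vanishes on the image of $\BM^1_i\ot Z_i$, which is all of $Z_i\ot X_i$. Since $Z_i\ne0$, we get $g_i=0$.

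None of the conditions imposed on $i$ depended on $g$, $d$ or $N$. This proves Theorem~\ref{transfer}. \qed

\section{Solution of Specht's problem up to nilpotence}

\subsection{Limits of T-prime T-ideals}

\begin{thm}\label{limit}
Let $C$ be a commutative Noetherian ring, and let $P_i$ be T-prime T-ideals of $C\{x\}$, indexed by a set with an ultrafilter. Put
$$P=\{f:\ f\in P_i\text{ for almost all }i\}.$$
Then $P\subseteq P_i$ for almost all $i$.
\end{thm}
\begin{proof}
By Lemma~\ref{rad}(1), $P$ is T-prime. The ideal $\mathfrak c(P)$ is finitely generated, so it lies in almost all $\mathfrak c(P_i)$. Factoring it out, we may assume that $C$ is an integral domain and $\mathfrak c(P)=0$. We may also assume that $P\ne0$. Then $P$ contains a nonzero sparse identity, and almost all $P_i$ are PI. There are three cases.

{\it Case 1. $C$ has characteristic $p>0$.}
By Theorem~\ref{point}, $P_i$ is the set of identities of a pair $(A_i,\CS_i)$ in a tensor category $\V_i$. The set of identities of the ultraproduct $(A,\CS)$ is then $P$.

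By Remark~\ref{PI}, $P$ contains a polynomial \eqref{sparse} with $\alpha_\sigma=\sgn(\sigma)$. Hence $A$ has finite rank, by Theorem~\ref{point}, and so does $X=(\one\oplus A)^*$. Replace each $\V_i$ by $s\V_i$. Then $X$ is tame, by Theorem~\ref{tamep}. Theorem~\ref{transfer}, applied to the four morphisms of Remark~\ref{four}, gives $P\subseteq P_i$ for almost all $i$.

{\it Case 2. $C$ has characteristic $0$, and almost all $P_i$ have positive characteristic.}
Define $\V_i,A,\CS,X$ as before. Applying tensor functors to the $\V_i$ does not change the $P_i$. So it suffices to make $X$ tame in this way, and conclude as in Case 1.

Using Corollary~\ref{ext}, we first make each $\End_{\V_i}(\one)$ algebraically closed. Then $L=\End_\V(\one)$ is algebraically closed of characteristic 0. By Theorem~\ref{point}, a nonzero element of some $LS_N$ kills $A^{\ot N}$. Thus $A$, and hence $X$, is killed by a Schur functor. By Deligne's theorem \cite{D2}, the tensor category generated by $X$ has a tensor functor to superspaces over $L$. Say that $X$ goes to $L^{r|t}$.

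Let $\mathcal C$ be the quotient of $\Sym(X\ot X^*)$ which represents the idempotent endomorphisms $\epsilon$ of $X$ satisfying
$$\alt_{r+1}\,\epsilon^{\ot(r+1)}=0,\qquad\Bigl(\sum_{\sigma\in S_{t+1}}\sigma\Bigr)(1-\epsilon)^{\ot(t+1)}=0.$$
Its image in superspaces is a finitely generated commutative superalgebra with exactly one $L$-point, namely the projection onto $L^{r|0}$. This superalgebra is therefore nonzero and finite dimensional. So $\mathcal C$ is an object $(\mathcal C_i)$ of $\V$.

For almost all $i$, the object $\mathcal C_i$ is a nonzero commutative algebra over which $X_i$ has such an idempotent. Apply Corollary~\ref{ext} to $\mathcal C_i$, and then pass to $\Z/2$-graded objects. In the new ultraproduct, $X=E_0\oplus(\bar\one\ot E_1)$ with $E_0,E_1$ of finite rank. So $X$ is tame, by Remark~\ref{tame0}.

{\it Case 3. Almost all $P_i$ have characteristic $0$.}
Let $F$ be the fraction field of $C$. Since $C$ is infinite and $C\{x\}/P$ is torsionfree, $FP$ is a T-prime T-ideal of $F\{x\}$. By Kemer's classification \cite{K1}, $FP=F\ot_\Q P_0$ for a T-ideal $P_0$ of $\Q\{x\}$. By his finite basis theorem, $P_0$ has a finite basis with integer coefficients. This basis lies in $P$, and hence in almost all $P_i$.

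Every $f\in P$ lies in $(C\ot\Q)\ot_\Q P_0$. So a nonzero integer multiple of $f$ is a consequence of the basis, and thus $f\in P_i$ for all these $i$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) Suppose that $\CI_1\subsetneq\CI_2\subsetneq\cdots$ are T-semiprime. By Lemma~\ref{rad}(2), there are T-prime T-ideals $P_i\supseteq\CI_i$ with $P_i\not\supseteq\CI_{i+1}$. Their limit along a nonprincipal ultrafilter contains every $\CI_j$. By Theorem~\ref{limit} it is contained in some $P_i$, a contradiction.

(2) By (1), we can choose a finite $\Gamma_0\subseteq\Gamma$ for which $\sqrt{\langle\Gamma_0\rangle}$ is maximal. This T-radical contains $\Gamma$.

(3) Otherwise, take a maximal T-semiprime $\CI$ which is not such an intersection. It is proper and not T-prime, so $\CJ\CJ'\subseteq\CI$ for T-ideals $\CJ,\CJ'$ properly containing $\CI$. Lemma~\ref{rad}(2) gives $\CI=\sqrt\CJ\cap\sqrt{\CJ'}$, contrary to the choice of $\CI$.
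\end{proof}

\subsection{Applications to varieties}

A variety is called T-prime if its T-ideal is. The first corollary extends the decomposition theorem of \cite{BRV} to relatively free algebras of infinite rank.

\begin{cor}\label{comp}
Over a commutative Noetherian ring, every variety of associative algebras has finitely many maximal T-prime subvarieties, and each of its T-prime subvarieties lies in one of them. The T-prime varieties satisfy the descending chain condition.
\end{cor}
\begin{proof}
A T-prime T-ideal containing $P_1\cap\dots\cap P_r$ contains some $P_j$. Apply Theorem~\ref{main}(3) and (1).
\end{proof}

\begin{cor}
Each T-prime T-ideal is the T-radical of a finitely based T-ideal. In particular, there are only countably many T-prime varieties of associative rings, and likewise of algebras over any finite or countable field.
\end{cor}
\begin{proof}
Apply Theorem~\ref{main}(2) to the T-prime T-ideal itself.
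\end{proof}

Finally, a given variety of rings has maximal T-prime subvarieties outside Kemer's list in only finitely many characteristics.

\begin{cor}
Let $\CI$ be a T-ideal of $\Z\{x\}$. For all but finitely many primes $p$, every T-prime T-ideal of characteristic $p$ containing $\CI$ contains a T-prime T-ideal of characteristic $0$ which contains $\CI$.
\end{cor}
\begin{proof}
Exclude the characteristics of the finitely many minimal T-prime T-ideals over $\CI$ given by Corollary~\ref{comp}.
\end{proof}

\end{document}
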